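\documentclass[10pt]{amsart}
\usepackage[margin=2.5cm]{geometry}
\usepackage{amsmath,amssymb,amsthm,hyperref}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{rmk}[thm]{Remark}
\def\A{\mathbb A}\def\C{\mathbb C}\def\Q{\mathbb Q}\def\R{\mathbb R}\def\Z{\mathbb Z}
\def\GL{\mathrm{GL}}\def\Sp{\mathrm{Sp}}\def\SO{\mathrm{SO}}\def\Sym{\mathrm{Sym}}
\def\vol{\mathrm{vol}}\def\pr{\mathrm{pr}}\def\tr{\mathrm{tr}}\def\Nm{\mathrm N}
\def\fo{\mathfrak o}\def\fp{\mathfrak p}\def\kk{\mathsf k}\def\ii{\sqrt{-1}}
\def\cA{\mathcal A}\def\cB{\mathcal B}\def\cD{\mathcal D}\def\cH{\mathcal H}
\def\cL{\mathcal L}\def\cO{\mathcal O}\def\cW{\mathcal W}
\def\<{\langle}\def\>{\rangle}

\title[A $p$-adic regulator formula for even symmetric powers]{A $p$-adic regulator formula for the near central non-critical values of even symmetric power $L$-functions}
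\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
Let $\Pi$ be a Hilbert cusp form of parallel weight two over a totally real field $F$ of degree $d$, ordinary above $p$ and with a Steinberg component. Assume Leopoldt's conjecture for $F$. We compute the ratio of the $p$-adic and complex values at the non-critical point $s=1$ for the symmetric fourth $L$-function of $\Pi$, and for suitable quadratic twists of all even symmetric powers. Up to sign and explicit local factors, it is the ratio of two operators of degree $d$ on the cohomology of $\SO(2r+1,1)$: the product of the derived diamond operators, and the Hodge star. This is the identity predicted jointly by the conjectures of Perrin-Riou, Prasanna and Venkatesh. We prove it for Hilbert--Siegel cusp forms of any genus.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Let $F$ be a totally real field of degree $d$ and $p$ an odd prime unramified in $F$. Fix an isomorphism $\C\simeq\overline\Q_p$. Let $\Pi$ be a cuspidal automorphic representation of $\GL_2(\A_F)$ of parallel weight two, with central character $\omega$. Assume that $\Pi_{v_0}$ is a twist of the Steinberg representation for some $v_0\nmid p$, and that $\Pi_\fp$ is unramified and ordinary for all $\fp\mid p$. Write $a_\fp,b_\fp$ for the roots of the Hecke polynomial, with $a_\fp$ the unit root.

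Fix $r\ge1$ and a Hecke character $\chi$ such that
\begin{equation}\label{E:chi}
\chi^2=1,\qquad \chi_v=\mathrm{sgn}^r\ \ (v\mid\infty),\qquad \chi_\fp=1\ \ (\fp\mid p).
\end{equation}
Put $M=\Sym^{2r}\Pi\otimes\omega^{-r}\chi$. The point $s=1$ is not critical for $L(s,M)$, and the regulator in Beilinson's conjecture is a determinant of size $d$. For $r=2$ and $\chi=1$ this is the value studied by Chen \cite{Che}. In weights at least three, he expressed it through the top degree Whittaker period of $\Sym^2\Pi$. One expects the transcendental part of such a value to be a regulator. A regulator has a $p$-adic counterpart, and replacing one by the other should turn the complex $L$-value into the $p$-adic $L$-value. We prove this for regulators defined in the cohomology of arithmetic groups.

Let $\cW$ be the disc of continuous characters $\Z_p^\times\to\C_p^\times$ that agree with $x\mapsto x^{-1}$ on roots of unity. Through the norm, a point $\xi\in\cW$ of finite order gives a totally odd Hecke character of $F$, and $s=0$ is critical for $M\otimes\xi$. Let $\tau_\fp$ be the unramified representation of $\GL_r(F_\fp)$ with Satake parameters $\alpha_{\fp,i}=(a_\fp/b_\fp)^i$ for $1\le i\le r$. Put
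\begin{equation}\label{E:Ep}
E_p(s,\xi)=\prod_{\fp\mid p}\gamma(s,\tau_\fp\otimes\xi_\fp,\psi_\fp^{-1})^{-1},
\quad\text{so that}\quad
E_p(1,\mathbf 1)=\prod_{\fp\mid p}\prod_{i=1}^r\frac{1-\alpha_{\fp,i}^{-1}}{1-\alpha_{\fp,i}q_\fp^{-1}}.
\end{equation}
The $p$-adic $L$-function of $M$ is the unique quotient $\cL$ of bounded analytic functions on $\cW$ with
\begin{equation}\label{E:interp}
\cL(\xi)=E_p(0,\xi)\,L^{(p\infty)}(0,M\otimes\xi)
\end{equation}
for almost all $\xi$ of finite order. We do not divide by a period, since that would only rescale $\cL$. We construct $\cL$ below and show that it is regular at $x^{-1}$. This point lies outside the range of interpolation and corresponds to $s=1$, $\xi=\mathbf 1$. Put $L_p(1,M)=\cL(x^{-1})$.

In \S\,\ref{S:reg} we attach to $M$ a quotient $Y$ of a product of $d$ hyperbolic spaces of dimension $2r+1$, and two spaces $\cH^\pm$ of harmonic cusp forms of degree $rd$ on $Y$. There are two maps from $\cH^+$ to the cohomology in the complementary degree $(r+1)d$. One is the Hodge star $*$ for the metric of curvature $-1$ on each factor. The other is the product $\beta=\beta_1\cdots\beta_d$ of the derived diamond operators at $p$. We show that there is a unique number $\lambda(M)$ with
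\[
\<u,\beta v\>=\lambda(M)\,\<u,*v\>\qquad(u\in\cH^-,\ v\in\cH^+),
\]
where $\<\ ,\ \>$ is the Poincar\'e pairing.

\begin{thm}\label{T:main}
Assume Leopoldt's conjecture for $F$ and $p$, which holds if $F/\Q$ is abelian. Then
\[
L_p(1,M)=\pm\left(\frac{r!}{(2\pi)^r}\right)^{d}\cdot E_p(1,\mathbf 1)\cdot L^{(p\infty)}(1,M)\cdot\lambda(M).
\]
\end{thm}

The sign depends on orientations. The factor $r!/(2\pi)^r$ equals $\prod_{i=1}^r\Gamma_\C(1+i)/\Gamma_\C(i)$, the change in the complex gamma factors of $M$ between $s=0$ and $s=1$. The theorem applies to $\Sym^4,\Sym^8,\dots$ of any elliptic curve over $\Q$ with non-integral $j$-invariant, at every odd prime of good ordinary reduction.

\begin{cor}\label{C:main}
Keep the assumptions of Theorem \ref{T:main}.
\begin{itemize}
\item[(1)] $L_p(1,M)\ne0$ if and only if $\<\cH^-,\beta\cH^+\>\ne0$. In that case every non-zero $v\in\cH^+$ generates a free module over the exterior algebra on $\beta_1,\dots,\beta_d$.
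\item[(2)] Let $F'/F$ be a totally real quadratic extension with character $\eta$, split at all $\fp\mid p$ and satisfying Leopoldt's conjecture. Then $\lambda(M_{F'})=\pm\lambda(M)\lambda(M\otimes\eta)$.
\end{itemize}
\end{cor}

\begin{rmk}
The automorphic representation underlying $\cH^\pm$ has parameter $M\oplus\mathbf 1$, with adjoint $\wedge^2M\oplus M$. The first summand is critical at $s=1$. By the conjecture of Prasanna--Venkatesh \cite{PV}, $*$ should therefore be the Beilinson regulator of $M(1)$. By its $p$-adic counterpart \cite{Ven,HT,KhR}, $\beta$ should be the $p$-adic regulator of the same motivic classes. With these identifications, Theorem \ref{T:main} is the formula conjectured by Perrin-Riou \cite{PR}.

We construct no motivic classes, so we do not prove any one of these conjectures by itself. Nor do we prove that $L_p(1,M)\ne0$, or treat higher weights. The passage from $\Pi$ to a Siegel modular form uses Arthur's classification \cite{Art}, and so rests on the stabilization of the twisted trace formula. The result for Siegel modular forms, Theorem \ref{T:Siegel}, does not use it.
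\end{rmk}

\begin{rmk}
The model for Theorem \ref{T:main} is the case $r=0$, the $p$-adic class number formula of Leopoldt and Colmez \cite{Col}. For $r=1$ and $F=\Q$, Beilinson--Flach elements give a $p$-adic regulator formula for the corresponding Rankin--Selberg value \cite{BDR}. Non-critical adjoint values were expressed through periods in cohomology by Hida \cite{Hid} and Balasubramanyam--Raghuram \cite{BR}. Lee \cite{Lee} and Wang \cite{Wan} interpolate such values in the weight, whereas we evaluate the cyclotomic $p$-adic $L$-function outside its range of interpolation. We know of no published formula of this type for $r\ge2$.
\end{rmk}

\subsection{A sketch of the proof}
We transfer $\Sym^{2r}\Pi$ to a holomorphic cusp form on $\Sp_{2r}$, and take its Kudla--Millson lift to $Y$. The classes in $\cH^\pm$ are then combinations of totally geodesic cycles. Two such cycles meet in flats of dimension $d$, indexed by positive definite matrices $T$ of size $2r$. The Steinberg place lets us arrange that all these flats are compact. The fundamental group of a flat is then a group of units in a totally real quadratic extension of $F$, with character $\eta_T$. The proof has two parts.
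\begin{itemize}
\item The doubling method expresses $\cL$ through a $p$-adic family of Eisenstein series on $\Sp_{4r}$. At $x^{-1}$ its $T$-th coefficient contains $L_p(1,\eta_T)$. The same local integrals compute $\<u,*v\>$, by the Rallis inner product formula.
\item The number $\<u,\beta v\>$ is a $p$-adic limit of sums of $p$-adic regulators of flats. By the formulas of Siegel and Colmez, the flats indexed by $T$ contribute that $T$-th coefficient.
\end{itemize}
Thus the theorem follows from the class number formulas for all the characters $\eta_T$ together.

Several tools come from earlier work. The section at $p$, and its evaluation by a Godement--Jacquet integral, follow B\"ocherer--Schmidt \cite{BS} and Liu \cite{Liu}. Inner products of theta classes on hyperbolic manifolds were studied in \cite{KM88}. Lemma \ref{L:St} uses the Fourier transform of a matrix coefficient to control supports, an idea of Li--Liu \cite{LL}. For modular curves, intersections of geodesics were related to $p$-adic Eisenstein series in \cite{DPV}, and theta lifts were used to compute derived Hecke operators in \cite{DHRV}.

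The objects in Theorem \ref{T:main} are defined in \S\,\ref{S:reg}. In \S\,\ref{S:proof} we deduce the theorem from Theorems \ref{T:Rallis}, \ref{T:measure} and \ref{T:padic}. The first two are proved in \S\,\ref{S:doubling} and the third in \S\,\ref{S:flats}.

\subsection{Notation}
Let $\fo$ be the ring of integers of $F$, $\fo_p=\fo\otimes\Z_p$, $\A=\A_F$, and $\Nm$ the norm to $\Q$. The residue field at $v$ has $q_v$ elements. The real embeddings $\sigma_1,\dots,\sigma_d$ are also regarded as maps $F\otimes\Q_p\to\overline\Q_p$. Let $\psi=\psi_\Q\circ\tr$, where $\psi_\R(x)=e^{2\pi\ii x}$. For $\xi\in\cW$ of finite order, the Hecke character $\xi$ sends a uniformizer at $v\nmid p$ to $\xi(q_v)$. It equals $\xi^{-1}\circ\Nm$ on $\fo_p^\times$ and is ramified at every $\fp\mid p$. We write $\cO$ for the ring of integers of a large finite extension of $\Q_p$.

Let $G=\Sp_{2r}$, and embed $G\times G$ in $\Sp_{4r}$ in the standard way. In either symplectic group put
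\[
m(a)=\begin{pmatrix}a&0\\0&{}^ta^{-1}\end{pmatrix},\quad
n(b)=\begin{pmatrix}1&b\\0&1\end{pmatrix},\quad
\bar n(b)={}^tn(b),\quad
w=\begin{pmatrix}0&-1\\1&0\end{pmatrix}.
\]
Let $P=LN$ be the Siegel parabolic of $G$ and $\bar N$ the opposite unipotent radical. Let $g^\dagger$ be the conjugate of $g\in G$ by $\left(\begin{smallmatrix}0&1\\1&0\end{smallmatrix}\right)$. Put $\rho=r+\frac12$. Symmetric matrices of size $2r$ are written
\[
T=[T_1,B,T_2]=\begin{pmatrix}T_1&B/2\\{}^tB/2&T_2\end{pmatrix}.
\]
For non-singular $T$ put $\eta_T=\chi\cdot(\,\cdot\,,(-1)^r\det T)$. We write $T>0$ if $T$ is totally positive definite. For an $n$-tuple $x$ in a quadratic space, put $T(x)=\frac12((x_i,x_j))$. A sign $\pm$ never depends on $T$, $\xi$, the integer $m$ below, or the test vectors.

\subsection{Measures}\label{SS:measure}
Quadratic spaces and spaces of symmetric matrices carry self-dual measures. The fibre of $x\mapsto T(x)$ over a non-singular $T$ carries the quotient measure $dx/dT$. For $2r$-tuples in Euclidean space $\R^{2r+2}$ and $T>0$, the fibre has volume $c_0\det(2T)^{1/2}$ for some constant $c_0$. Put
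\[
c=r!\,\pi^{-r}c_0 .
\]
For $H=\SO(V)$ as below, write the Tamagawa measure as $\mu_\infty\times\mu$, where $\mu_\infty$ pushes forward to the hyperbolic volume on the symmetric space. Fix a Haar measure on $G(\A)$, the same at all real places.

\section{Regulators in the cohomology of $\SO(2r+1,1)$}\label{S:reg}

Let $\chi$ satisfy \eqref{E:chi}. Let $\Sigma$ be an irreducible cuspidal automorphic representation of $G(\A)$ such that:
\begin{itemize}
\item[(a)] for $v\mid\infty$, $\Sigma_v$ is the holomorphic discrete series of scalar weight $r+1$;
\item[(b)] every $\Sigma_v$ is tempered, and $\Sigma_{v_0}$ is the Steinberg representation for some finite $v_0\nmid p$;
\item[(c)] for $\fp\mid p$, $\Sigma_\fp$ is unramified with Satake parameters $1,\alpha_{\fp,1}^{\pm1},\dots,\alpha_{\fp,r}^{\pm1}$, where each $\alpha_{\fp,i}$ has negative valuation and $\alpha_\fp=q_\fp^{r(r+1)/2}\prod_i\alpha_{\fp,i}$ is a $p$-adic unit;
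\item[(d)] the standard $L$-function $L(s,\Sigma\times\chi)$ is holomorphic and non-zero at $s=1$.
\end{itemize}
Put $\alpha=\prod_\fp\alpha_\fp$. Define $\tau_\fp$ and $E_p$ as in \eqref{E:Ep}. By (c), $E_p(1,\mathbf 1)$ is finite and non-zero.

\subsection{Derived diamond operators}
Let $V$ be a quadratic space over $F$ with discriminant character $\chi$, of signature $(2r+1,1)$ at all real places and split above $p$. Put $H=\SO(V)$. Choose a basis
\[
e_1,\dots,e_r,\ e_0,e_0^*,\ e_1^*,\dots,e_r^*
\]
of $V\otimes\Q_p$ made of orthogonal hyperbolic pairs $(e_i,e_i^*)$, and let $\Lambda$ be its $\fo_p$-span. Let $K_p\subset\SO(\Lambda)$ be the stabilizer of the span of $e_1,\dots,e_r$ modulo $p$. For neat $K=K_pK^p$ put
\[
\cD=\prod_{i=1}^d\{z\in V\otimes_{\sigma_i}\R\mid (z,z)=-1\},\qquad Y=H(F)\backslash(\cD\times H(\A_f))/K .
\]
We keep both sheets of each hyperboloid. A non-zero $F$-rational volume form $\Omega$ on $V$ orients $\cD$ and $Y$.

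Let $t\in H(F\otimes\Q_p)$ multiply $e_i$ by $p$ and $e_i^*$ by $p^{-1}$ for $i\ge1$, and fix $e_0,e_0^*$. Let $Y_m$ be the manifold of level $K_m=K\cap t^mKt^{-m}$. It has two covering maps to $Y$, namely $\pr_1[z,h]=[z,h]$ and $\pr_2[z,h]=[z,ht^m]$.

Modulo $p^m$, the group $K_m$ preserves the span $X$ of $e_1^*,\dots,e_r^*$, and acts on $X^\perp/X$ with determinant one. It therefore acts on the class of $e_0$ by a character $\nu:K_m\to(\fo/p^m)^\times$. The homomorphisms $\log_p\circ\,\sigma_i\circ\nu$ define classes $b_i\in H^1(Y_m,\cO/p^m)$. For a product $b$ of such classes put
\[
U_b^{(m)}=\pr_{1*}(b\cup\pr_2^*(\,\cdot\,)),\qquad U=U^{(1)}_1 .
\]
By the Iwahori factorization, the correspondence $Y_{m+m'}$ is the composite of $Y_m$ and $Y_{m'}$. Also, $\nu$ is a diagonal matrix entry, so it is unchanged under conjugation by $t$. The projection formula gives $U_b^{(m)}U_{b'}^{(m')}=U_{b\cup b'}^{(m+m')}$, modulo any power of $p$ for which the left side is defined.

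On the ordinary part of $H^*(Y,\cO)$, where $U$ is invertible, we can thus define
\[
\beta_i=\lim_{m}U^{(m)}_{b_i}U^{-m},\qquad
\beta=\beta_1\cdots\beta_d=\lim_mU^{(m)}_{\mathbf b}U^{-m},\qquad \mathbf b=b_1\cup\dots\cup b_d .
\]
These are the derived diamond operators of \cite{KhR} for the factor $\SO(2)$ of the Levi subgroup $\GL_r\times\SO(2)$. They anticommute with each other, and commute with $H(\A_f^p)$ as $K^p$ varies.

\subsection{Special cycles}
Let $x\in V^n$ with $T(x)>0$. The submanifold $\cD_x=\{z\in\cD\mid z\perp x\}$ has codimension $nd$, and the functions $(z,x_j)$ co-orient it. For $T>0$ and $\varphi\in\mathcal S(V(\A_f)^n)^K$, the locally finite cycle
\[
\sum_{h\in H(\A_f)/K}\ \sum_{T(x)=T}\varphi(h^{-1}x)\,\cD_x\times\{h\}
\]
descends to a cycle $Z(T,\varphi)$ on $Y$. It has a class in $H^{nd}(Y,\C)$.

Let $\varphi_p^-$ be the characteristic function of the $x\in\Lambda^r$ that reduce modulo $p$ to a basis of the span of $e_1,\dots,e_r$. Let $\varphi_p^+$ be that of the $y\in\Lambda^r$ with $\det((e_i,y_j))_{1\le i,j\le r}\in\fo_p^\times$. Both are $K_p$-invariant. Put $\varphi_{p,m}^+(y)=\varphi_p^+(p^{-m}t^{-m}y)$.

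\begin{lemma}\label{L:count}
If $T(y)\equiv0\pmod{p^{2m}}$, then $\sum_{k\in K/K_m}\varphi^+_{p,m}(k^{-1}y)=\varphi_p^+(y)$.
\end{lemma}

\begin{proof}
Write $y=(y_1,y_0,y_2)$, with blocks of $r$, $2$ and $r$ rows. The support of $\varphi^+_{p,m}$ is given by
\begin{equation}\label{E:supp}
y_1\equiv0\pmod{p^{2m}},\qquad y_0\equiv0\pmod{p^m},\qquad y_2\in\GL_r(\fo_p).
\end{equation}
It lies in the support of $\varphi_p^+$, so we may assume $\varphi_p^+(y)=1$. The cosets are represented by the unipotent elements
\[
(y_1,y_0,y_2)\longmapsto\bigl(y_1-a^*y_0+(S-\tfrac12a^*a)y_2,\ y_0+ay_2,\ y_2\bigr).
\]
Here $a$ and $S$ are integral, $S$ is skew-symmetric, and $a^*$ is the adjoint of $a$ for the hyperbolic plane. Such an element lies in $K_m$ exactly when $p^m\mid a$ and $p^{2m}\mid S$.

A suitable $a$ makes $y_0=0$. The condition on $T(y)$ then says that $y_1y_2^{-1}$ is skew-symmetric modulo $p^{2m}$, so a suitable $S$ achieves \eqref{E:supp}. If both $y$ and its image satisfy \eqref{E:supp}, then $p^m\mid a$ and $p^{2m}\mid S$. So exactly one coset contributes.
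\end{proof}

Let $\varphi^\pm=\varphi_p^\pm\otimes\varphi^{\pm,p}$ and $\varphi_m^+=\varphi^+_{p,m}\otimes\varphi^{+,p}$. From now on $m$ runs through the multiples of a fixed positive integer. It is chosen so that $m(p^m)\in G(\A_f^p)$ fixes the Schwartz functions and modular forms under discussion, and so that $\varphi^{\pm,p}(p^mx)=\varphi^{\pm,p}(x)$. For $p$-integral $T>0$, rescaling by $p^m$ and Lemma \ref{L:count} give
\begin{equation}\label{E:Eichler}
\pr_2^*Z(T,\varphi^+)=Z(p^{2m}T,\varphi_m^+),\qquad U^m[Z(T,\varphi^+)]=[Z(p^{2m}T,\varphi^+)].
\end{equation}

\subsection{Ordinary functionals}
Put $\Sigma^-=\overline\Sigma$ and $\Sigma^+=\{g\mapsto f(g^\dagger)\mid f\in\Sigma\}$. The pairing
\[
\cB(f^-,f^+)=\int_{G(F)\backslash G(\A)}f^-(g)f^+(g^\dagger)\,dg
\]
on $\Sigma^-\times\Sigma^+$ is non-degenerate and invariant under the pairs $(g,g^\dagger)$. Factor it as $\prod_v\cB_v$.

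Let $J_\fp\subset G(\fo_\fp)$ be the preimage of $P(\fo/\fp)$, and $e_J$ the projector onto $J_\fp$-invariants. Let $\omega_\tau$ be the zonal spherical function of $\tau_\fp$. Put $U_\fp^*=q_\fp^{r(r+1)}e_J\,m(p)^{-1}$.

\begin{lemma}\label{L:vectors}
There are $J_\fp$-fixed vectors $f_\fp^\pm\in\Sigma_\fp^\pm$, unique up to scalars, with $U_\fp^*f_\fp^\pm=\alpha_\fp f_\fp^\pm$. We have $\cB_\fp(f_\fp^-,f_\fp^+)\ne0$. For every $a\in\GL_r(F_\fp)$ with integral entries,
\[
\cB_\fp(m(a)^{-1}f_\fp^-,f_\fp^+)=|\det a|^{(r+1)/2}\omega_\tau(a)\,\cB_\fp(f_\fp^-,f_\fp^+).
\]
\end{lemma}

\begin{proof}
We omit $\fp$. The $J$-fixed vectors of $\Sigma^-$ map isomorphically onto the $L(\fo)$-fixed vectors of the $\bar N$-coinvariants \cite[\S\,2]{Cas}. Since $\Sigma$ is tempered, it is a summand of the representation induced from $\tau$. Hence these coinvariants contain $|\det|^{-(r+1)/2}\tau^\vee$. Let $f^-$ correspond to its spherical vector.

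For integral $a$ and any $J$-fixed $f$, the vector $m(a)^{-1}f$ is $N(\fo)$-fixed. So $e_J$ acts on it by averaging over $\bar N(p\fo)L(\fo)$. Computing in the coinvariants gives
\[
e_J\,m(a)^{-1}f^-=|\det a|^{(r+1)/2}\omega_\tau(a)f^- .
\]
Since $\bar N(p\fo)L(\fo)\subset J^\dagger$, this averaging does not change the pairing with a $J$-fixed vector. This proves the last formula for any $J$-fixed $f^+$. As $m(p)^\dagger=m(p)^{-1}$, it also shows that $U^*$ is self-adjoint for $\cB$.

If $f\ne0$ is $J$-fixed, then its average over $J^\dagger$ is its average over $\bar N(\fo)$. This is non-zero, because $f$ has non-zero image in the coinvariants. Hence $\cB$ is non-degenerate on $J$-fixed vectors. Finally, the eigenvalues of $U^*$, with multiplicity, are among the $2^r$ numbers $q^{r(r+1)/2}\prod_i\alpha_i^{\pm1}$. By (c), the eigenvalue $\alpha_\fp$ is simple. The remaining assertions follow.
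\end{proof}

We only use vectors $f^\pm\in\Sigma^\pm$ that have these components above $p$ and weight $-(r+1)$ at infinity. Put $\ell^\pm(\mathcal F)=\int_{G(F)\backslash G(\A)}\mathcal Ff^\pm\,dg$. On $P(\fo_p)$-fixed vectors define
\[
U_G=\sum_{X\in\Sym_r(\fo/p^2)}n(X)m(p).
\]
A high power of $U_G$ sends any such smooth vector to one fixed by $J=\prod J_\fp$. On $J$-fixed forms, $\ell^\pm\circ U_G=\alpha\ell^\pm$. If $\mathcal F$ is holomorphic of weight $r+1$ and $T$ is $p$-integral, then the Fourier coefficients satisfy $a_T(U_G^m\mathcal F)=a_{p^{2m}T}(\mathcal F)$. Indeed, the number $p^{dr(r+1)}$ of cosets cancels the automorphy factor.

The holomorphic forms of weight $r+1$, level $J$ and given tame level form a finite dimensional space. On it, $\ell^\pm$ is a finite sum $\sum_Tc_T^\pm a_T$. Hence every $P(\fo_p)$-fixed holomorphic form $\mathcal F$ of that weight and tame level satisfies
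\begin{equation}\label{E:ell}
\alpha^{-m}\ell^\pm(U_G^m\mathcal F)=\alpha^{-m}\sum_Tc_T^\pm\,a_{p^{2m}T}(\mathcal F)\qquad(m\gg0),
\end{equation}
and this number does not depend on $m$.

\subsection{Theta classes}
At a real place, choose an orthogonal basis of vectors of norm $\pm1$, whose last vector $z_0$ is negative. At $z_0$ the Kudla--Millson form is
\begin{equation}\label{E:KM}
\sum_I\varphi_I\,dz_I,\qquad \varphi_I(x)=2^{r/2}\det(x_I)e^{-\pi|x|^2}.
\end{equation}
Here $I$ runs through the subsets of $\{1,\dots,2r+1\}$ of size $r$, and $x_I$ is the corresponding square submatrix of $x$. The norm $|x|$ is Euclidean, and the forms $dz_I$ are orthonormal.

Together with $\varphi\in\mathcal S(V(\A_f)^r)^K$, these forms give a theta series $\theta(\varphi)$ with values in the closed $rd$-forms on $Y$. By \cite{KM90}, its cohomology class is a holomorphic modular form of weight $r+1$. For $T>0$ its $T$-th coefficient is $[Z(T,\varphi)]$, up to a universal sign which we absorb in the co-orientation. Put
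\begin{equation}\label{E:uv}
u=\alpha^{-m}\ell^-(U_G^m\theta(\varphi^-)),\qquad v=\alpha^{-m}\ell^+(U_G^m\theta(\varphi^+))\qquad(m\gg0).
\end{equation}
Let $\cH^-$ and $\cH^+$ be the spans of these forms, as $K^p$ and the components of $\varphi^\pm$ and $f^\pm$ outside $p\infty$ vary. The identity in Lemma \ref{L:count} shows that $U^m\theta(\varphi^+)$ and $U_G^m\theta(\varphi^+)$ have the same Fourier expansion. So $U^mv=\alpha^mv$, and $\beta$ is defined on $\cH^+$.

By Lemma \ref{L:St} below, the theta lifts $\Theta^\pm$ of $\Sigma^\pm$ to $\mathrm O(V)$ are cuspidal. They have the infinitesimal character of the trivial representation, so the forms in $\cH^\pm$ are harmonic. Being rapidly decreasing, $u$ defines a class with compact support \cite{Bor}. Put $\<u,w\>=\mu(K)\int_Yu\cup w$. This does not depend on $K^p$.

\section{Proof of the main result}\label{S:proof}

We call $V$ \emph{admissible} if, for each finite $v\nmid p$, the doubling integral of $\Sigma_v$ at $s=\frac12$ is non-zero on some Siegel--Weil section of $V_v$. Admissible spaces exist, by \S\,\ref{SS:data}.

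\begin{thm}\label{T:Siegel}
Let $\Sigma$ satisfy {\rm(a)--(d)}, and let $V$ be admissible. There is a unique quotient $\cL$ of bounded analytic functions on $\cW$ with
\[
\cL(\xi)=E_p(0,\xi)L^{(p\infty)}(0,\Sigma\times\chi\xi)
\]
for almost all $\xi$ of finite order. It is regular at $x^{-1}$. The pairing $\<u,*v\>$ on $\cH^-\times\cH^+$ is non-degenerate. If Leopoldt's conjecture holds for $F$ and $p$, then
\[
\cL(x^{-1})\,\<u,*v\>=\pm\left(\frac{r!}{(2\pi)^r}\right)^dE_p(1,\mathbf 1)\,L^{(p\infty)}(1,\Sigma\times\chi)\,\<u,\beta v\>
\]
for all $u\in\cH^-$ and $v\in\cH^+$.
\end{thm}

\begin{proof}
In \S\,\ref{SS:data} we choose a finite set $S$ of places and one pair $u,v$. Let $S'$ be the set of places of $S$ prime to $p\infty$. Theorems \ref{T:Rallis}, \ref{T:measure} and \ref{T:padic} give
\begin{align*}
d^S\<u,*v\>&=\pm2\bigl((\ii)^{r}r!\,(4\pi)^{-r}C_\infty\bigr)^dC_p\,\mathcal Z(x^{-1})\,E_p(1,\mathbf 1)\,L^S(1,\Sigma\times\chi),\\
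(2^rc)^d\cA(\xi)&=C_\infty^dC_p\,\mathcal Z(\xi)\,E_p(0,\xi)\,L^S(0,\Sigma\times\chi\xi),\\
d^S\<u,\beta v\>&=\pm2\bigl((\ii)^{r}c\bigr)^d\cA(x^{-1}).
\end{align*}
Here $d^S$, $C_\infty$ and $C_p$ are non-zero constants, and $\cA$ is a bounded analytic function on $\cW$. The function $\mathcal Z(\kappa)$ is rational in the $\kappa(q_v)$ for $v\in S'$, and it is finite and non-zero at $x^{-1}$. Only the third formula uses Leopoldt's conjecture.

Write $L(s,\Sigma_v\times\chi_v)=Q_v(q_v^{-s})^{-1}$. Temperedness gives $Q_v(q_v^{-1})\ne0$. Put
\[
\cL(\kappa)=\frac{(2^rc)^d\,\cA(\kappa)}{C_\infty^dC_p\,\mathcal Z(\kappa)\prod_{v\in S'}Q_v(\kappa(q_v))}.
\]
This is regular at $x^{-1}$, and the second formula gives the interpolation property. Uniqueness holds because a non-zero bounded power series cannot be divisible by $((1+X)^{p^n}-1)/((1+X)^{p^{n_0}}-1)$ for all $n$. Dividing the third formula by the first proves the identity for the chosen pair, for which $\<u,*v\>\ne0$.

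It remains to show that the two pairings are proportional. By Howe duality \cite{GT} and \cite[Corollary 7.1.3]{KR94}, the cuspidal representations $\Theta^\pm$ are irreducible, and the theta maps are tensor products of local maps. Hence $\cH^\pm$ is a quotient of the component $\Theta^{\pm,p\infty}$. Both pairings are invariant under $H(\A_f^p)$. Since $2r<\dim V$, the character $\det$ of $\mathrm O(V_v)$ is not a quotient of $\mathcal S(V_v^{2r})$ \cite[Appendix]{Ral}. So both pairings pull back to $\mathrm O(V)(\A_f^p)$-invariant pairings on $\Theta^{-,p\infty}\times\Theta^{+,p\infty}$. By Schur's lemma they are proportional, and the non-zero pairing $\<u,*v\>$ is non-degenerate.
\end{proof}

\begin{proof}[Proof of Theorem \ref{T:main} and Corollary \ref{C:main}]
The Steinberg component shows that $\Pi$ is non-CM. By Newton--Thorne \cite{NT}, $\Sym^{2r}\Pi\otimes\omega^{-r}$ is a cuspidal representation of $\GL_{2r+1}(\A)$. It is self-dual with trivial central character, and it is tempered \cite{Bla}. It is thus a simple generic parameter for $G$, and every member of its global packet occurs in the discrete spectrum \cite[Theorem 1.5.2]{Art}. Choose a member $\Sigma$ that is holomorphic at infinity, Steinberg at $v_0$ and spherical above $p$. It has weight $r+1$ and is cuspidal \cite{Wal}. Condition (c) follows from ordinarity, and (d) from \cite{JS}. The identity of Theorem \ref{T:Siegel} is unaffected by the choice of Euler factors at the finitely many ramified places. This proves Theorem \ref{T:main}.

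The first assertion of (1) is now immediate. For the second, $\beta v\ne0$ by non-degeneracy, and every non-zero ideal of an exterior algebra contains its top degree. For (2), note that $L^{(p\infty)}$ and $E_p$ for $M_{F'}$ are the products of those for $M$ and $M\otimes\eta$. By \eqref{E:interp}, so is $\cL$. Now apply Theorem \ref{T:main} three times.
\end{proof}

\section{Interpolation of the standard $L$-functions for $\Sp_{2r}$}\label{S:doubling}

\subsection{Local zeta integrals}
Let $I(s,\chi)$ be the representation of $\Sp_{4r}$ unitarily induced from the character $\chi|\det|^s$ of its Siegel parabolic. Put $\delta=w\,n\left(\begin{smallmatrix}0&1_r\\1_r&0\end{smallmatrix}\right)$. For a local section $\Phi$ put
\[
Z_v(\Phi)=\int_{G(F_v)}\Phi(\delta(g,1))\,\cB_v(gf_v^-,f_v^+)\,dg,\qquad
W_T(\Phi)=\int\Phi(wn(b))\psi_v(-\tr\,Tb)\,db .
\]
We normalize $\cB_v(f^-_v,f^+_v)=1$ for $v\mid\infty$ and $v\notin S$. For a section of $I(s,\chi\xi)$ that is spherical outside $S$, the basic identity of the doubling method \cite{PSR,LR} is
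\begin{equation}\label{E:doubling}
d^S(s,\chi\xi)\,(\ell^-\otimes\ell^+)\bigl(E(\Phi)|_{G\times G}\bigr)=L^S(s+\tfrac12,\Sigma\times\chi\xi)\prod_{v\in S}Z_v(\Phi_v).
\end{equation}
Here $E(\Phi)$ is the Eisenstein series and $d^S(s,\chi)=L^S(s+\rho,\chi)\prod_{j=1}^rL^S(2s+2j-1,\chi^2)$. Put $d^S=d^S(\frac12,\chi)$.

For $\varphi\in\mathcal S(V_v^{2r})$, the Weil representation gives the Siegel--Weil section $\Phi_\varphi(g)=(g\varphi)(0)$ in $I(\frac12,\chi_v)$. For non-singular $T$, Fourier inversion gives
\begin{equation}\label{E:density}
W_T(\Phi_\varphi)=\gamma_v\,O_{T,v}(\varphi),\qquad O_{T,v}(\varphi)=\int_{T(x)=T}\varphi\,\frac{dx}{dT}.
\end{equation}
Here $\gamma_v$ is the Weil index of $V_v^{2r}$. It is $\pm1$ at the real places, so the product over the finite places is $\pm1$.

For finite $v$ and $\kk\in C_c^\infty(\Sym_{2r}(F_v))$, let $\Phi[\kk]$ be the section supported on the big cell with
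\[
\Phi[\kk](wn(b))=\hat\kk(b)=\int\kk(T)\psi_v(\tr\,Tb)\,dT .
\]
It is defined for every inducing character, and $W_T(\Phi[\kk])=\kk(T)$. Suppose that $T(x)$ is non-singular on the support of $\varphi$. Then $\Phi_\varphi=\Phi[\kk]$ for $\kk(T)=\gamma_vO_{T,v}(\varphi)$, since the two sections agree on the dense big cell.

Let $b=\left(\begin{smallmatrix}X_1&D\\{}^tD&X_2\end{smallmatrix}\right)$ with $D$ invertible. Then $\delta\,(m(D)^{-1}n(X_1),n(X_2))=m(\mathrm{diag}({}^tD,1))\,wn(b)$. Put
\[
g_b=\bar n(-X_2)\,m(D)^{-1}n(X_1).
\]
In these coordinates the Haar measure on $G$ is a constant times $|\det D|^{-2\rho}db$. Up to this constant, for $\Phi[\kk]\in I(s,\chi)$ we have
\begin{equation}\label{E:bigcell}
Z_v(\Phi[\kk])=\int\hat\kk(b)\,\chi(\det D)|\det D|^{s-\rho}\,\cB_v(g_bf_v^-,f_v^+)\,db .
\end{equation}

Let $\kk_p$ be the characteristic function of the $p$-integral $[T_1,B,T_2]$ with $p\mid T_1$ and $B\in\GL_r(\fo_p)$. For $\xi$ trivial or of finite order in $\cW$, put $\kk_{p,\xi}(T)=\kk_p(T)\xi_p(\det B)$. For any section $\Phi\in I(s,\xi_p)$, right translation gives
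\begin{equation}\label{E:Levi}
W_T(m(a)\Phi)=\xi_p(\det a)^{-1}|\det a|^{\rho-s}\,W_{{}^taTa}(\Phi).
\end{equation}
It follows that $\Phi[\kk_{p,\xi}]$ is fixed by $P(\fo_p)\times P(\fo_p)$.

\begin{lemma}\label{L:p}
There is $C\ne0$, independent of $s$, $\xi$ and $m$, such that for $m\gg0$,
\[
Z_p\bigl((U_G^m\otimes U_G^m)\Phi[\kk_{p,\xi}]\bigr)=C\,\alpha^{2m}E_p(s+\tfrac12,\xi).
\]
\end{lemma}

\begin{proof}
We work at one prime $\fp$, with $\mathrm{Re}(s)$ large. Let $\phi$ be $\xi_\fp\circ\det$ on $\GL_r(\fo_\fp)$, extended by zero to all matrices. By \eqref{E:Levi}, the section in the lemma is $\Phi[\kk]$, where
\[
\kk([T_1,B,T_2])=q^{2mr(r+1)}\xi_\fp(p)^{-2mr}q^{2mr(s-\rho)}\phi(p^{2m}B)
\]
for integral $T_1,T_2$, and $\kk=0$ otherwise. So $\hat\kk$ is supported on integral $X_1,X_2$, and these act trivially on $f^\pm_\fp$. Substitute $p^{2m}D$ for $D$ in \eqref{E:bigcell}. We obtain a constant times
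\[
q^{2mr(r+1)}\int\hat\phi(D)\,\xi_\fp(\det D)|\det D|^{s-\rho}\,\cB_\fp(m(p^{2m}D)^{-1}f_\fp^-,f_\fp^+)\,dD .
\]
For $m\gg0$, the matrix $p^{2m}D$ is integral on the support of $\hat\phi$. By Lemma \ref{L:vectors}, the expression equals
\[
\alpha_\fp^{2m}\,\cB_\fp(f_\fp^-,f_\fp^+)\int\hat\phi(D)\,\xi_\fp(\det D)\,\omega_\tau(D)|\det D|^{s+r/2}\,d^\times D .
\]
This is a Godement--Jacquet integral for $\tau_\fp\otimes\xi_\fp$ at $s+\frac12$. In its functional equation \cite{GJ}, the dual integral is $\vol(\GL_r(\fo_\fp))$. The lemma follows.
\end{proof}

\begin{lemma}\label{L:St}
Let $v=v_0$, and let $V_v$ be either quadratic space of dimension $2r+2$ with character $\chi_v$. There are $\varphi_v^\pm\in\mathcal S(V_v^r)$ and $f_v^\pm$ such that:
\begin{itemize}
\item[(1)] $Z_v(\Phi_{\varphi_v^-\otimes\varphi_v^+})\ne0$;
\item[(2)] if $\varphi_v^-(x)\varphi_v^+(y)\neq0$, then $T(x)$, $T(y)$ and $T=T(x,y)$ are non-singular, and $\eta_{T,v}\ne1$.
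\end{itemize}
Moreover, the global theta lifts $\Theta^\pm$ are cuspidal.
\end{lemma}

\begin{proof}
Take any non-zero $f_v^\pm$. At $s=-\frac12$, formula \eqref{E:bigcell} pairs $\hat\kk$ with a non-zero function of $b$. The square of its $L^2$-norm is a constant times
\[
\int_{G(F_v)}|\det g_{11}|\cdot|\cB_v(gf_v^-,f_v^+)|^2\,dg,
\]
where $g_{11}$ is the upper left block of $g$. Consider the Cartan double coset of $m(\mathrm{diag}(a_1,\dots,a_r))$ with $|a_1|\ge\dots\ge|a_r|\ge1$, and put $\Xi=\prod|a_i|^{2(r+1-i)}$. The coset has volume $O(\Xi)$. On it, matrix coefficients of the Steinberg representation are $O(\Xi^{-1})$, and $|\det g_{11}|\le\prod|a_i|$. So the norm is finite. In particular, \eqref{E:bigcell} converges absolutely for $\mathrm{Re}(s)\ge-\frac12$.

By Plancherel's theorem, $\kk\mapsto Z_v(\Phi[\kk])|_{s=-1/2}$ is integration against a non-zero $L^2$-function of $T$. It is therefore non-zero on the characteristic functions $\kk$ of arbitrarily small neighbourhoods of some $T_0$. We may take $T_0$ and its two diagonal blocks to be non-singular.

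Let $M^*:I(s,\chi_v)\to I(-s,\chi_v)$ be the intertwining operator normalized by $W_{T_0}\circ M^*=W_{T_0}$. By \eqref{E:Levi}, it also preserves $W_T$ for $T$ near $T_0$. The unipotent radical has no non-singular characters on the quotient of $I(s,\chi_v)$ by the sections supported on the big cell. Hence $M^*\Phi[\kk]=\Phi[\kk]$ when the neighbourhood is small. The local functional equation \cite[\S\,9]{LR} now reads
\[
Z_v(\Phi[\kk])\big|_{-s}=e(s)\,\frac{\gamma(s+\frac12,\Sigma_v\times\chi_v,\psi_v)}{\gamma(s+\frac12,\eta_{T_0},\psi_v)}\,Z_v(\Phi[\kk])\big|_{s},
\]
where $e(s)$ is a non-zero monomial in $q_v^{-s}$. Up to such a monomial, $\gamma(s,\Sigma_v\times\chi_v,\psi_v)$ equals $L(1-s+r,\chi_v)/L(s+r,\chi_v)$. This is finite and non-zero at $s=1$. The number $\gamma(1,\eta,\psi_v)^{-1}$ is finite, and vanishes for $\eta=1$. Taking $s=\frac12$, we find that $\eta_{T_0}\ne1$ and $Z_v(\Phi[\kk])|_{s=1/2}\ne0$.

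Binary spaces with character $\eta_{T_0}\neq1$ exist with both Hasse invariants. So both choices of $V_v$ represent $T_0$. Hence $\Phi[\kk]=\Phi_\varphi$ for some $\varphi$ supported over the support of $\kk$. Write $\varphi$ as a sum of products with smaller supports. One of them satisfies (1) and (2).

By (1), the theta lift of $\Sigma_v^\pm$ is non-zero in dimension $2r+2$ in both Witt towers. The two first occurrence dimensions add up to $4r+4$ \cite{SZ}, so both equal $2r+2$. Cuspidality follows from the tower property \cite{Ral}.
\end{proof}

At a real place, let $\Phi_s\in I(s,\mathrm{sgn}^{r+1})$ be the section of scalar weight $r+1$ with $\Phi_s(1)=1$.

\begin{lemma}\label{L:infty}
Let $v$ be a real place.
\begin{itemize}
\item[(1)] The number $C_\infty=Z_v(\Phi_{-1/2})$ is finite and non-zero, and
\[
\sum_IZ_v(\Phi_{\varphi_I\otimes\varphi_I})=\pm(\ii)^{r}\,r!\,(4\pi)^{-r}C_\infty .
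\]
\item[(2)] For non-singular $T$, the function $W_T(\Phi_s)$ is entire. At $s=-\frac12$ it equals $2^rc\,e^{-2\pi\tr\,T}$ if $T>0$, and it vanishes if $T$ has at least two negative eigenvalues.
\end{itemize}
\end{lemma}

\begin{proof}
(1) Write $\mathbf i=\ii\,1_r$ and $\Delta(g)=j(g,\mathbf i)\det\bigl((g\mathbf i+\mathbf i)/(2\ii)\bigr)$, where $j$ is the automorphy factor. A unit lowest weight vector of scalar weight $k$ has matrix coefficient $\Delta^{-k}$. Thus $\cB_v(gf_v^-,f_v^+)=\overline{\Delta(g)}^{\,-r-1}$. By Hua's integral \cite[\S\,2.3]{Hua}, for $a>2r$,
\[
\mathcal I(a)=\int_{G(\R)}|\Delta(g)|^{-a}dg=\mathrm{const}\cdot\prod_{1\le i\le j\le r}(a-i-j)^{-1}.
\]
In particular,
\[
\frac{\mathcal I(2r+3)}{\mathcal I(2r+1)}=\prod_{1\le i\le j\le r}\frac{i+j-1}{i+j+1}=\prod_{j=1}^r\frac{j+1}{2(2j+1)}=\binom{2r+1}{r}^{-1}.
\]
The automorphy factor of $\delta(g,1)$ at the base point is $\pm2^r\Delta(g)$. Hence $C_\infty=\pm2^{-r^2}\mathcal I(2r+1)$.

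The polynomial $\det(x_I)$ is pluriharmonic. So $\varphi_I$ is the product of a lowest weight vector of weight $r+\frac32$ in the positive variables and a highest weight vector of weight $-\frac12$ in the negative ones. Its Fourier transform is $(\ii)^r\varphi_I$. Therefore
\[
\Phi_{\varphi_I\otimes\varphi_I}(\delta(g,1))=\pm\int(g\varphi_I)(x)\hat\varphi_I(x)\,dx=\pm(\ii)^r\|\varphi_I\|^2\Delta(g)^{-r-1}|\Delta(g)|^{-1}.
\]
A Gaussian integral gives $\|\varphi_I\|^2=2^{-r^2}r!\,(4\pi)^{-r}$. There are $\binom{2r+1}r$ subsets $I$, and each contributes $\pm(\ii)^r\|\varphi_I\|^2\mathcal I(2r+3)$ with the same sign. This proves (1).

(2) Put $a=(s+\rho+r+1)/2$ and $b=(s+\rho-r-1)/2$. Let $\Gamma_n$ be the Siegel gamma function. If $T$ has $k$ negative eigenvalues, then $W_T(\Phi_s)$ is $\Gamma_{2r-k}(a)^{-1}\Gamma_k(b)^{-1}$ times an entire function \cite[Theorem 4.2]{Sh82}. At $s=-\frac12$ we have $b=-\frac12$, which is a pole of $\Gamma_k$ for $k\ge2$.

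For $T>0$, \cite[(1.29)]{Sh82} expresses $W_T(\Phi_s)$ as a constant independent of $s$ times the continuation of
\[
\frac{e^{-2\pi\tr\,T}}{\Gamma_{2r}(a)\Gamma_{2r}(b)}\int_{y>0}e^{-2\tr\,y}\det(y+2\pi T)^{a-\rho}\det(y)^{b-\rho}\,dy .
\]
At $s=-\frac12$ this is $2^r\Gamma_{2r}(\rho)^{-1}e^{-2\pi\tr\,T}$. At $s=\frac12$ it is $\pi^r\det(2T)^{1/2}\Gamma_{2r}(r+1)^{-1}e^{-2\pi\tr\,T}$. Note that $\Gamma_{2r}(r+1)/\Gamma_{2r}(\rho)=r!$. Finally, $\Phi_{1/2}$ is the Siegel--Weil section of the Gaussian on Euclidean space $\R^{2r+2}$, whose Weil index in \eqref{E:density} is $1$. So $W_T(\Phi_{1/2})=c_0\det(2T)^{1/2}e^{-2\pi\tr\,T}$. Comparing the two values proves (2).
\end{proof}

\subsection{Test vectors and the complex inner product}\label{SS:data}
At a finite place, $I(\frac12,\chi_v)$ is spanned by the Siegel--Weil sections of the two spaces of dimension $2r+2$ \cite{KR92}. For tempered $\Sigma_v$, the doubling integral converges at $s=\frac12$ and is not identically zero \cite{LR,Yam}. So at least one of the two spaces is admissible. At unramified places, the space with a self-dual lattice is admissible. At $v_0$ both are, by Lemma \ref{L:St}. We use the choice at $v_0$ to make the product of the Hasse invariants trivial. Hence an admissible global $V$ exists.

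Fix such a $V$. Let $S$ consist of the places dividing $2p\infty$ and those where $F$, $\chi$, $\Sigma$ or $V$ is ramified. Outside $S$ take unramified data. At $v_0$ take the data of Lemma \ref{L:St}. At the other places of $S'$ take any $\varphi_v^\pm$ and $f_v^\pm$ with non-zero zeta integral. Define $u,v$ by \eqref{E:uv}, and put $\varphi=\varphi^-\otimes\varphi^+$.

On the support of $\varphi_p$, the map $T(\cdot)$ is a submersion modulo $p$. The number of its solutions modulo $p$ is the same for all $T$ in the support of $\kk_p$. Indeed, in the coordinates of Lemma \ref{L:count}, $x$ and $B$ determine $y_2$, the block $y_0$ is free, and $T_2$ prescribes the symmetric part of ${}^ty_2y_1$. Hence $\Phi_{\varphi_p}=c_1\Phi[\kk_p]$ for some $c_1\ne0$.

We now extend the finite components of $\Phi_\varphi$ to sections of $I(s,\chi\xi)$.
\begin{itemize}
\item Above $p$ take $c_1\Phi[\kk_{p,\xi}]$. Put $C_p=c_1C$, with $C$ as in Lemma \ref{L:p}.
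\item At $v_0$ take $\Phi[\kk_0]$, where $\kk_0(T)=W_T(\Phi_{\varphi_{v_0}})$.
\item At the other finite places take the standard section through $\Phi_{\varphi_v}$.
\end{itemize}
For $v\nmid p\infty$, the section depends only on $X_v=\xi(q_v)q_v^{-s-1/2}$. It equals $\Phi_{\varphi_v}$ when $X_v=q_v^{-1}$. Its zeta integral is a rational function $Z_v(X_v)$. Put
\[
\mathcal Z(\kappa)=\prod_{v\in S'}Z_v(\kappa(q_v))\qquad(\kappa\in\cW).
\]
This is finite and non-zero at $x^{-1}$. The same holds at almost all $\xi$ of finite order, since $\xi\mapsto\xi(q_v)$ has finite fibres.

\begin{thm}\label{T:Rallis}
We have
\[
d^S\<u,*v\>=\pm2\bigl((\ii)^{r}r!\,(4\pi)^{-r}C_\infty\bigr)^dC_p\,\mathcal Z(x^{-1})\,E_p(1,\mathbf 1)\,L^S(1,\Sigma\times\chi).
\]
\end{thm}

\begin{proof}
By \eqref{E:KM} and \S\,\ref{SS:measure}, $\<u,*v\>$ is a sum over tuples $(I_1,\dots,I_d)$. Each term is the Tamagawa integral over $H(F)\backslash H(\A)$ of a product of two theta lifts. As $\det$ does not occur in $\mathcal S(V_v^{2r})$, this integral is invariant under $\mathrm O(V)(\A)$. It is therefore twice the integral over $\mathrm O(V)(F)\backslash\mathrm O(V)(\A)$ with total volume one. The lifts to the smaller spaces in the Witt tower vanish, by the proof of Lemma \ref{L:St}. The Rallis inner product formula \cite[Theorem 1.3]{GQT} then says that the last integral is $L^S(1,\Sigma\times\chi)/d^S$ times the product of the local zeta integrals at $S$. Apply Lemmas \ref{L:p} and \ref{L:infty}(1).
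\end{proof}

\subsection{The Eisenstein measure}
Let $\eta\ne1$ be a totally even quadratic character, trivial above $p$. By Deligne--Ribet \cite{DR}, there is a power series $\mathcal G_\eta$ on $\cW$ with coefficients in $\Z_p$ such that $\mathcal G_\eta(\xi)=L^{(p\infty)}(0,\eta\xi)$ for $\xi$ of finite order.

Let $\epsilon_1,\dots,\epsilon_d$ be independent units of relative norm one in the quadratic extension $F_\eta$. Extend each $\sigma_i$ to $F_\eta$, and put
\[
R_\eta=\frac{\det(\log_p\sigma_i\epsilon_j)}{\det(\log|\sigma_i\epsilon_j|)}.
\]
This does not depend on the units or on the extensions. Colmez \cite{Col} proved that the residue of the $p$-adic zeta function of a totally real field is obtained from the complex residue by removing the Euler factors above $p$ and replacing $\log$ by $\log_p$ in the regulator. Under Leopoldt's conjecture for $F$, we may divide his formula for $F_\eta$ by that for $F$. This gives
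\begin{equation}\label{E:Colmez}
\mathcal G_\eta(x^{-1})=R_\eta\,L^{(p\infty)}(1,\eta).
\end{equation}
This is our only use of Leopoldt's conjecture.

Let $T$ be non-singular and $v\nmid p\infty$. Define $P_{T,v}(X_v)$ to be $W_T(\Phi_v)/L(s+\frac12,\eta_{T,v}\xi_v)$, multiplied by the local factor of $d^S(s,\chi\xi)$ when $v\notin S$.

For $v\notin S$ this is the normalized Siegel series. It is a polynomial over $\Z[q_v^{-1}]$, and equals $1$ for almost all $v$ \cite[Theorem 13.6]{Sh97}. For $v\in S'$, the integral $W_T(\Phi_v)$ stabilizes on a compact open set \cite{Kar}. Its integrand is a power of $X_v$ times a $p$-adic unit times one of finitely many constants. Volumes of compact open subgroups are $p$-adic units times a fixed constant. So $P_{T,v}$ is a Laurent polynomial whose coefficients are $p$-adically bounded, uniformly in $T$.

For $T>0$ with $\kk_p(T)\kk_0(T)\ne0$, the character $\eta_T$ is non-trivial, totally even and trivial above $p$. Put
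\[
A_T(\kappa)=c_1\,\kappa(\Nm\det B)^{-1}\,\mathcal G_{\eta_T}(\kappa)\prod_{v\nmid p\infty}P_{T,v}(\kappa(q_v)),
\]
and put $A_T=0$ for all other $T$. The functions $A_T$ are analytic on $\cW$ and uniformly bounded. Let $O_T(\varphi)$ be the product of the $O_{T,v}(\varphi_v)$ over the finite places, regularized by $L(1,\eta_T)$. By \eqref{E:density} and \eqref{E:Colmez},
\begin{equation}\label{E:AT}
A_T(x^{-1})=\pm\,d^S\cdot\Nm(\det B)\cdot R_{\eta_T}\cdot O_T(\varphi).
\end{equation}
With $c_T^\pm$ as in \eqref{E:ell}, define the finite sums
\[
\cA_m=\alpha^{-2m}\sum_{T_1,T_2}c^-_{T_1}c^+_{T_2}\sum_BA_{[p^{2m}T_1,\,B,\,p^{2m}T_2]} .
\]

\begin{thm}\label{T:measure}
The functions $\cA_m$ converge pointwise on $\cW$ to a bounded analytic function $\cA$. For almost all $\xi$ of finite order,
\[
(2^rc)^d\cA(\xi)=C_\infty^dC_p\,\mathcal Z(\xi)\,E_p(0,\xi)\,L^S(0,\Sigma\times\chi\xi).
\]
\end{thm}

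\begin{proof}
Fix $\xi$, take $\Phi_s$ at the real places, and restrict $d^S(s,\chi\xi)E(\Phi)$ to $\Sp_{4r}(F\otimes\R)$. Its $T$-th Fourier coefficient vanishes unless $T$ lies in the support of $\kk_p$. Such a $T$ is non-singular, so the coefficient is
\[
c_1\kk_{p,\xi}(T)\,L^{(p\infty)}(s+\tfrac12,\eta_T\xi)\prod_{v\nmid p\infty}P_{T,v}(X_v)
\]
times the archimedean Whittaker functions. All these coefficients are holomorphic at $s=-\frac12$. By strong approximation, so is the series.

Suppose $T$ is not totally positive. If it has at least two negative eigenvalues at some real place, its coefficient vanishes at $s=-\frac12$ by Lemma \ref{L:infty}(2). If it has exactly one at some place, the non-trivial character $\eta_T\xi$ is even there, and $L^{(p\infty)}(0,\eta_T\xi)=0$. So the value at $s=-\frac12$ is a holomorphic modular form of weight $r+1$, with coefficients $(2^rc)^dA_T(\xi)$. Its tame level is independent of $\xi$.

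Restrict this form to $G\times G$, and apply \eqref{E:ell} in both variables. We see that $\cA_m(\xi)$ is constant for $m\gg0$. By \eqref{E:doubling} and Lemmas \ref{L:p} and \ref{L:infty}, this constant is the one stated.

Let $X$ be the coordinate $\kappa(1+p)-1$ on $\cW$. For each $n$ and all large $m,m'$, the difference $\cA_m-\cA_{m'}$ vanishes at the roots of $(1+X)^{p^n}-1$. It is therefore divisible by this distinguished polynomial, with uniformly bounded quotient. These polynomials tend to zero coefficientwise and pointwise on $\cW$. This proves the convergence.
\end{proof}

\section{$p$-adic volumes of compact flats}\label{S:flats}

We keep the data of \S\,\ref{SS:data}. Let $T>0$ have size $2r$. Let $\mathbf x=(x,y)\in V^{2r}$ contribute to $Z(T,\varphi)$. Its orthogonal complement is a plane with character $\eta_T$, and $\eta_T\ne1$ by Lemma \ref{L:St}(2). The stabilizer $H_{\mathbf x}$ is the norm one torus of $F_{\eta_T}$, and $H_{\mathbf x}(F\otimes\R)$ acts simply transitively on $\cD_{\mathbf x}$. So $Z(T,\varphi)$ is a finite weighted sum of compact flat tori of dimension $d$. We first compute its weighted volume, following Siegel and Weil \cite{Wei}.

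\begin{lemma}\label{L:volume}
We have $\mu(K)\,\vol(Z(T,\varphi))=2\,c^d\,\Nm(\det2T)^{1/2}\,O_T(\varphi)$.
\end{lemma}

\begin{proof}
By Witt's theorem, $H$ is transitive on the rational and the local solutions of $T(\mathbf x)=T$. By the Hasse principle, both sides vanish if there is no rational solution. At each place, let $\mu'_v$ be the measure on $H_{\mathbf x}(F_v)$ for which the quotient measure on the fibre is $dx/dT$. All three measures come from rational gauge forms. So the product of the $\mu'_v$, regularized by $L(1,\eta_T)$, is the Tamagawa measure of $H_{\mathbf x}$, of total volume $2$. Summing over $H_{\mathbf x}(\A_f)\backslash H(\A_f)/K$, we find that the volume of $Z(T,\varphi)$ for $\mu'_\infty$ is $2\,O_T(\varphi)/\mu(K)$.

At a real place, $\mu'_v$ is a constant $c'$ times arc length. The constant is an absolute value of a ratio of differential forms at a base point $z_0\perp\mathbf x$. It does not change when we multiply $z_0$ by $\ii$. We may therefore compute it for $\SO(2r+2)$ acting on the sphere $S^{2r+1}$, where the flat is a circle of length $2\pi$. There
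\[
\frac{2\pi^{r+1}}{r!}=\vol(S^{2r+1})=c_0\det(2T)^{1/2}\cdot2\pi c' .
\]
So $c'=c^{-1}\det(2T)^{-1/2}$, and the lemma follows.
\end{proof}

Now let $T=[T_1,B,T_2]$ lie in the support of $\kk_p$, with $p^{2m}\mid T_2$. Then $(-1)^r\det2T\equiv(\det B)^2\pmod{p^{2m}}$. Let $\delta_T\in\fo_p^\times$ be the square root of $(-1)^r\det2T$ congruent to $\det B$ modulo $p^{2m}$.

\begin{lemma}\label{L:flat}
Let $\mathcal C$ be one of the flat tori in $Z(T,\varphi^-\otimes\varphi_m^+)$ on $Y_m$. Then
\[
\int_{\mathcal C}\mathbf b\equiv\pm(\ii)^{rd}\cdot\frac{\Nm(\delta_T)}{\Nm(\det2T)^{1/2}}\cdot R_{\eta_T}\cdot\vol(\mathcal C)\pmod{p^m},
\]
with a sign independent of $\mathcal C$.
\end{lemma}

\begin{proof}
Let $\mathcal C$ come from $\cD_{\mathbf x}\times\{h\}$, and write $(x,y)=h_p^{-1}\mathbf x$. Since $B$ is invertible, $x$ and $y$ span a unimodular sublattice of $\Lambda$. By \eqref{E:supp}, $y$ spans $X$ modulo $p^m$. So the orthogonal complement of this sublattice maps isometrically onto $X^\perp/X$ modulo $p^m$. It has a hyperbolic basis $e,e^*$ lifting $e_0,e_0^*$.

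Let $\gamma\in H_{\mathbf x}(F)$ lie in the fundamental group of $\mathcal C$. It acts on $h_pe$ by a unit $\epsilon(\gamma)$, and $\nu(h_p^{-1}\gamma h_p)\equiv\epsilon(\gamma)$ modulo $p^m$. For a positively oriented basis $\gamma_1,\dots,\gamma_d$, it follows that
\[
\int_{\mathcal C}\mathbf b\equiv\det(\log_p\sigma_i\epsilon(\gamma_j))=R_{\eta_T}\det(\log|\sigma_i\epsilon(\gamma_j)|).
\]
The last determinant is $\vol(\mathcal C)\prod_is_i$. Here $s_i=1$ if the flow expanding the isotropic line of $\sigma_i(h_pe)$ is positively oriented on the $i$-th factor, and $s_i=-1$ otherwise.

To find $s_i$, take a hyperbolic basis $e',e''$ of $\mathbf x^\perp\otimes_{\sigma_i}\C$. The number $\jmath=\Omega(\mathbf x,e',e'')$ depends only on the line through $e'$. We may take $e',e''$ real, so $\jmath$ is real. At a point $z=ae'+be''$ of the hyperbola we have $ab<0$. The flow expanding $e'$ has tangent vector $\dot z=ae'-be''$, and $\Omega(\mathbf x,z,\dot z)=-2ab\,\jmath$. So, up to a universal sign, $s_i$ is the sign of $\sigma_i\Omega(x,y,e,e^*)$.

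Put $\Omega_0=\Omega(e_1,\dots,e_r,e_1^*,\dots,e_r^*,e_0,e_0^*)$. Comparing Gram determinants shows that $\Omega(x,y,e,e^*)/\Omega_0$ is a square root of $(-1)^r\det2T$. Modulo $p$ it equals $\det B$, so it is $\delta_T$. Hence
\[
s_i=\pm\frac{\sigma_i\Omega_0}{|\sigma_i\Omega_0|}\cdot\frac{\sigma_i\delta_T}{\sigma_i(\det2T)^{1/2}} .
\]
The first quotient is independent of $\mathcal C$. Its square is $(-1)^r$, since $s_i^2=1$. Take the product over $i$.
\end{proof}

The manifold $Y_m$ need not be compact. The next lemma shows that its ends do not affect our intersection numbers.

\begin{lemma}\label{L:cusp}
Modulo $p^{\lfloor m/3\rfloor}$, the class $\mathbf b$ lifts to a class $\tilde{\mathbf b}$ with compact support on $Y_m$.
\end{lemma}

\begin{proof}
The $F$-rank of $H$ is at most one. Each component of the Borel--Serre boundary of $Y_m$ is therefore a $K(\Gamma,1)$, where $\Gamma$ is the stabilizer of an isotropic line $l$ in a neat arithmetic group. The group $\Gamma$ acts trivially on the definite space $l^\perp/l$. It acts on $l$ through a free group of units of $F$, of rank at most $d-1$.

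An element $\gamma$ acting trivially on $l$ satisfies $(\gamma-1)^3=0$. The corresponding value of $\nu$ then satisfies $(\nu-1)^3\equiv0$ modulo $p^m$. So modulo $p^{\lfloor m/3\rfloor}$, each $b_i|_\Gamma$ is inflated from a free abelian group of rank less than $d$. The product of $d$ such classes is zero. Thus $\mathbf b$ vanishes on the boundary, and it lifts.
\end{proof}

\begin{thm}\label{T:padic}
Assume Leopoldt's conjecture for $F$ and $p$. Then
\[
d^S\<u,\beta v\>=\pm2\bigl((\ii)^{r}c\bigr)^d\cA(x^{-1}).
\]
\end{thm}

\begin{proof}
By Lemma \ref{L:St}(2), the series $\theta(\varphi^\pm)$ have no singular Fourier coefficients. By \eqref{E:ell} and \eqref{E:uv}, for $m\gg0$ the class of $u$ is represented by the cycle
\[
u_m=\alpha^{-m}\sum_{T_1>0}c^-_{T_1}Z(p^{2m}T_1,\varphi^-).
\]
The analogous statement holds for $v$. We may replace the expression for $\ell^+$ by that for $\alpha^{-m_1}\ell^+\circ U_G^{m_1}$, with $m_1$ large and fixed. This does not change the values of $\cA$ at points of finite order, so it does not change $\cA$. Then $v$ is represented by $\sum_{T_2>0}c^+_{T_2}Z(T_2,\varphi^+)$.

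The group $H^*(Y,\cO)$ is finitely generated. So, after multiplying $f^\pm$ by a power of $p$ independent of $m$, we may assume that all these cycles are integral. We may also assume that $[u_m]$ is the image of a fixed class $u_c\in H_c^{rd}(Y,\cO)$ representing $u$. Modulo $p^{\lfloor m/3\rfloor}$, consider
\[
\mathcal J_m=\int_{Y_m}\pr_1^*[u_m]\cup\tilde{\mathbf b}\cup\pr_2^*v .
\]
We compute it in two ways.

First replace $[u_m]$ by $u_c$. As $u_c$ has compact support, we may then replace $\tilde{\mathbf b}$ by $\mathbf b$. Since $U^mv=\alpha^mv$, we get
\[
\mathcal J_m=\int_Yu_c\cup U_{\mathbf b}^{(m)}v=\alpha^m\mu(K)^{-1}\<u,\beta v\>+o(1).
\]
Here $o(1)$ denotes a term tending to zero $p$-adically as $m\to\infty$.

Next intersect the cycles, using \eqref{E:Eichler}. Every contributing pair $(x,y)$ has non-singular Gram matrix. So $\cD_x$ and $\cD_y$ meet exactly when $T(x,y)>0$, and then they meet transversally. The intersection is a finite sum of compact tori, on which $\tilde{\mathbf b}$ and $\mathbf b$ have the same integral. Hence
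\[
\mathcal J_m=\pm\alpha^{-m}\sum_{T_1,T_2}c^-_{T_1}c^+_{T_2}\sum_B\int_{Z(T,\varphi^-\otimes\varphi_m^+)}\mathbf b,
\qquad T=[p^{2m}T_1,B,p^{2m}T_2]>0 .
\]
By Lemma \ref{L:count}, $\pr_1$ pushes $Z(T,\varphi^-\otimes\varphi_m^+)$ forward to $Z(T,\varphi)$. So these cycles have the same weighted volume. By Lemmas \ref{L:flat} and \ref{L:volume} and formula \eqref{E:AT}, the inner integral is congruent to
\[
\pm\frac{2((\ii)^rc)^d}{\mu(K)}\,\Nm(\delta_T)R_{\eta_T}O_T(\varphi)
=\pm\frac{2((\ii)^rc)^d}{\mu(K)\,d^S}\cdot\frac{\Nm(\delta_T)}{\Nm(\det B)}\cdot A_T(x^{-1}).
\]
The middle factor is $1$ modulo $p^{2m}$, and the $A_T$ are uniformly bounded. Therefore
\[
\mathcal J_m=\pm\alpha^m\,\frac{2((\ii)^rc)^d}{\mu(K)\,d^S}\,\cA_m(x^{-1})+o(1).
\]
Compare the two expressions for $\mathcal J_m$, divide by the unit $\alpha^m$, and let $m\to\infty$.
\end{proof}

\end{document}
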